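\documentclass[12pt]{amsart}

\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ran}{\operatorname{ran}}
\newcommand{\Ht}{\operatorname{ht}}
\newcommand{\pos}{\operatorname{pos}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\PFA}{\mathrm{PFA}}
\newcommand{\ZFC}{\mathrm{ZFC}}
\newcommand{\MA}{\mathrm{MA}}
\newcommand{\conc}{{}^{\frown}}

\begin{document}

\title[The basis problem for first countable spaces]{There is no small basis for the uncountable first countable spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct in $\ZFC$ an uncountable first countable regular space none of
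whose uncountable subspaces is discrete, is metrizable, or embeds in the
Sorgenfrey line. This refutes the three element basis conjecture for first
countable spaces. The space has no countable network, although its countable
power is hereditarily separable and hereditarily Lindel\"of. We also show that
every basis for the uncountable first countable regular spaces has at least
$2^{\aleph_1}$ elements.
\end{abstract}

\maketitle

\section*{Introduction}

In \cite{Gr89} Gruenhage proved that, under the Proper Forcing Axiom, a
cometrizable space\footnote{A space is {\em cometrizable} if it has a coarser
metric topology such that every point has a base of neighborhoods which are
closed in that topology. A {\em network} is a family of sets such that every
open set is the union of a subfamily. Regular spaces are assumed Hausdorff.}
with no uncountable discrete subspace either has a countable network or
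contains an uncountable subspace of the Sorgenfrey line. It was conjectured
(see \cite{Gr90,To98}) that $\PFA$ gives the uncountable regular spaces a three
element basis, namely a set of $\aleph_1$ reals with its discrete, metric and
Sorgenfrey topologies. Here a {\em basis} for a class of spaces is a subclass
such that every member of the class contains a copy of a member of the
subclass.

The analogous conjecture for linear orders was confirmed by Moore
\cite{Mo1}, and is now known to follow from the bounded form of $\PFA$
\cite{KM}. The topological conjecture, on the other hand, was refuted by
Moore's L space \cite{Mo2}. That space is not first countable, and by a theorem
of Szentmikl\'ossy \cite{Sz} no L space is first countable under
$\MA_{\aleph_1}$. The problem which remained, posed in the survey of Gruenhage
and Moore \cite{GM} and analyzed by Peng and Todor\v{c}evi\'c \cite{PT}, is
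whether the following statement is consistent.
\begin{quote}
Every uncountable first countable regular space has an uncountable subspace
which is discrete, or embeds in the real line, or embeds in the Sorgenfrey
line.
\end{quote}
A companion problem (see \cite{Gr90,GM}) asks whether it is consistent that a
regular space $X$ has a countable network whenever $X^\omega$ is hereditarily
separable and hereditarily Lindel\"of. Under $\PFA$ this holds for cometrizable
spaces \cite{Gr89}, while Ciesielski \cite{Ci} showed that it can fail under
Martin's Axiom. As far as we know, both problems have remained open.

We answer both of them negatively in $\ZFC$, by a single example. Moreover, the
conjecture cannot be repaired by adding a few spaces to the list: there are
$2^{\aleph_1}$ such examples, no two of which have homeomorphic uncountable
subspaces.

Parts of our argument resemble the proof of the five element basis theorem given by
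Veli\v{c}kovi\'c and Venturi \cite{VV}. They control the amalgamation of two
finite configurations in a coherent Aronszajn tree by a coloring induced on
nodes lying below them. Along a regular level sequence all coordinates branch
in the same way, so that a single pair of nodes governs the whole amalgamation.
In \cite{VV} this scheme shows that a forcing which adds a homogeneous set is
proper. We use a similar one for the opposite purpose, to show that a certain coloring
$\ell$ is unbounded on every uncountable set. Our induced colorings are limits
along sequences from an elementary submodel, and need no saturation hypothesis.
Two further ideas come from earlier work. Fixing the distance between two reals
first, and then reading off information at a level in a finite set determined
by that distance, is the method of Todor\v{c}evi\'c's square bracket operation
\cite{To87}. Raising an integer valued coloring one step at a time is the
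method of oscillation arguments such as that of \cite{Mo2}. What is new is a
recursion which makes these ideas compatible with first countability.

In \S 1 we fix the tree and the notation. In \S 2 we define $\ell$ and prove
that it is stable under small perturbations. In \S 3 we introduce the induced
colorings and establish the partition property of $\ell$. The spaces are
defined, and the main theorem is proved, in \S 4.

\section{Coherent trees}

Let $\W$ be the set of one-to-one functions from countable ordinals into
$\omega\setminus\{0\}$, ordered by inclusion. The domain of $s\in\W$ is its
{\em height} $\Ht(s)$. Each $s\in \W$ induces a well ordering $<_s$ of
$\ran(s)$, and this well ordering determines $s$. For $k\in\ran(s)$ we let
$$
s|k = s\restriction s^{-1}(k).
$$
An equation $s|k=t|k$ is understood to include the assertion that $k$ lies in
both ranges. Note that if $z\subseteq s$ and $k\in\ran(z)$ then $s|k=z|k$.

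\begin{definition}
We write $s\equiv_n t$ if $\ran(s)\cap n=\ran(t)\cap n$ and the orderings $<_s$
and $<_t$ agree on this set. For $s\neq t$ we let $n(s,t)$ be the largest $n$
such that $s\equiv_n t$.
\end{definition}

Since $0$ is never in the range, $n(s,t)\geq 1$. Each $\equiv_n$ has finitely
many classes, and a class is coded by a finite linear order.

Let $\pos(s,n)$ be the number of $k<n$ with $k<_s n$ if $n\in\ran(s)$, and
$\infty$ otherwise. If $n=n(s,t)$ then $\pos(s,n)\neq\pos(t,n)$. We define the
{\em direction} $d(s,t)$ to be $0$ if $\pos(s,n)<\pos(t,n)$ and $1$ otherwise.
We also put $d(s,s)=0$. The following is immediate from the definitions.

\begin{fact}\label{basic}
\begin{enumerate}
\item If $s\equiv_n t$ and $k\in\ran(s)\cap n$ then $s|k\equiv_n t|k$.
\item If $s\neq t$ then $d(t,s)=1-d(s,t)$.
\item If $s\neq t$, $n=n(s,t)$ and $t'\equiv_{n+1}t$, then $t'\neq s$,
$n(s,t')=n$ and $d(s,t')=d(s,t)$. \qed
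\end{enumerate}
\end{fact}

There is a sequence $(\varrho_\alpha:\alpha<\omega_1)$ in $\W$ such that
$\Ht(\varrho_\alpha)=\alpha$ and, for $\alpha<\beta$, the functions
$\varrho_\alpha$ and $\varrho_\beta\restriction\alpha$ differ in only finitely
many places (see \cite[II.5.9]{Ku}). We fix one and let
$$
T=\{\varrho_\alpha\restriction\xi:\xi\leq\alpha<\omega_1\}.
$$
This tree has height $\omega_1$ and countable levels. It is {\em coherent}: two
nodes of the same height differ in only finitely many places.

A {\em subtree} is an uncountable downward closed subset of $T$. For
uncountable $B\subseteq T$, let $R_B$ be the set of nodes which have
uncountably many extensions in $B$. As the levels are countable, $R_B$ is a
subtree, and every node of $R_B$ has a proper extension in $R_B$.

\begin{definition}
For $a,b\in T^m$, where $m\geq 1$, we write $a<b$ if $\Ht(a_i)<\Ht(b_j)$ for
all $i,j<m$. A {\em block family} is an uncountable $\A\subseteq T^m$ which is
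linearly ordered by $<$. It is a {\em chain family} in the subtree $R$ if every
$a\in\A$ satisfies $a_0\subseteq\dots\subseteq a_{m-1}\in R$.
\end{definition}

We write $R_\A$ for $R_B$, where $B=\{a_0:a\in\A\}$. An uncountable subset of
$T$ with at most one node on each level is regarded as a chain family with
$m=1$. By a {\em model} we mean a countable elementary submodel of
$H(\omega_2)$ containing $T$. If a block family $\A$ belongs to a model $M$,
then $a<b$ for all $a\in\A\cap M$ and $b\in\A\setminus M$.

\section{A coloring of the tree}

For $n\geq1$ let $Q_n$ be the path on $\{0,\dots,n\}$ with a loop added at $n$.
Thus $x$ and $y$ are adjacent, written $x\sim_n y$, iff $|x-y|=1$ or $x=y=n$.
Let $\lceil v\rceil_x$ denote the least integer which is $\geq v$ and has the
same parity as $x$. For $v<\omega$, $e<2$ and $x\leq n$ we put
$$
\psi_n(v,e,x)=
\begin{cases}
\min\{n,\ \max\{x,\lceil v\rceil_x\}\} & \text{if } v\leq n,\\
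\min\{n,\ \lceil\max\{2n-v,0\}\rceil_e\} & \text{if } v\geq n.
\end{cases}
$$
Both lines give $n$ when $v=n$. As $v$ grows, the path is first folded up onto
its loop and then brought down to the single vertex $e$.

\begin{fact}\label{psi}
\begin{enumerate}
\item $\psi_n(0,e,x)=x$.
\item If $v\leq n$ then $\psi_n(v,e,x)$ does not depend on $e$, and
$$\max\{v,x\}\leq\psi_n(v,e,x)\leq\max\{v+1,x\}.$$
\item If $v\geq 2n$ then $\psi_n(v,e,x)=e$.
\item If $|v-v'|\leq1$ and $x\sim_n x'$ then
$\psi_n(v,e,x)\sim_n\psi_n(v',1-e,x')$.
\end{enumerate}
\end{fact}

\begin{proof}
Only (4) needs an argument. Either $v,v'\leq n$ or $v,v'\geq n$, so the same
line of the definition applies to both. If it is the first line and $x=x'=n$,
then both values are $n$. In all other cases, the two numbers which are
truncated at $n$ have opposite parity and differ by at most $2$. So they are
consecutive, and their truncations are adjacent in $Q_n$.
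\end{proof}

\begin{definition}\label{ell}
We define $\ell(s,t)$, for $s,t\in\W$, by recursion on $\Ht(s)$. Let
$\ell(s,s)=0$. If $s\neq t$, let $n=n(s,t)$ and let $k_1<_s\dots<_s k_m$
enumerate $\ran(s)\cap n$. Put $x_m=d(s,t)$ and, for $i=m,\dots,1$,
$$
x_{i-1}=\psi_n\big(\ell(s|k_i,t|k_i),\ d(s|k_i,t|k_i),\ x_i\big).
$$
Finally, let $\ell(s,t)=x_0$.
\end{definition}

We call $k_1,\dots,k_m$ the {\em inputs} of $(s,t)$, and $\ell(s|k_i,t|k_i)$
the {\em value} of the input $k_i$. The inputs are always ordered by $<_s$,
which agrees with $<_t$ on them. An input of value $0$ has no effect, and the
first input is processed last. For tuples $a,b\in T^m$, we write
$\ell(b,a)\leq c$ if $\ell(b_i,a_i)\leq c$ for all $i<m$.

\begin{fact}\label{adjacent}
If $s\neq t$ and $n=n(s,t)$ then $\ell(s,t)\sim_n\ell(t,s)$. In particular,
$|\ell(s,t)-\ell(t,s)|\leq1$.
\end{fact}

\begin{proof}
We use induction on $\Ht(s)$. The pairs $(s,t)$ and $(t,s)$ have the same
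inputs in the same order, and $d(s,t)\sim_n d(t,s)$. An input $k$ with
$s|k=t|k$ has no effect on either computation. At any other input the two
directions are opposite and, by induction, the two values differ by at most
$1$. So Fact~\ref{psi}(4) keeps the two computations adjacent at every step.
\end{proof}

The next fact follows directly from Fact~\ref{psi}(1)--(3).

\begin{fact}\label{priority}
Let $s\neq t$ and $j\leq n=n(s,t)$. Suppose that $k$ is an input of $(s,t)$ of
value $v$, and that all earlier inputs have value at most $j$.
\begin{enumerate}
\item If $v\leq n$ then $\ell(s,t)\geq v$.
\item If $v\geq 2n$ then $\ell(s,t)\leq j+1$.
\item If $v\geq 2n$ and $j=0$ then $\ell(s,t)=d(s|k,t|k)$. \qed
\end{enumerate}
\end{fact}

\begin{fact}\label{prefix}
If $u\neq u'$ and $\sigma\conc u,\sigma\conc u'\in\W$, then each of $n$, $d$
and $\ell$ takes the same value on $(\sigma\conc u,\sigma\conc u')$ as on
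$(u,u')$.
\end{fact}

\begin{proof}
The range of $\sigma$ is disjoint from those of $u$ and $u'$, so
$\sigma\conc u\equiv_n\sigma\conc u'$ iff $u\equiv_n u'$. If $n=n(u,u')$ then
$n\notin\ran(\sigma)$, and prefixing $\sigma$ adds the same integer to
$\pos(u,n)$ and to $\pos(u',n)$. This takes care of $n$ and $d$. For $\ell$ we
use induction on $\Ht(u)$. The inputs which lie in $\ran(\sigma)$ have value
$0$. The remaining ones are the inputs $k$ of $(u,u')$, and for these
$(\sigma\conc u)|k=\sigma\conc(u|k)$ and
$(\sigma\conc u')|k=\sigma\conc(u'|k)$.
\end{proof}

The following lemma is the reason for the choice of $\psi_n$. The case $c=0$
will give the regularity of our spaces, and the general case will be used to
raise the value of $\ell$.

\begin{lemma}\label{stable}
Let $s\neq t$ and $n=n(s,t)$. Every sufficiently large integer $N$ has the
following property. Suppose that $c\leq n$, $t'\equiv_N t$, and
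$$
\ell(s|k,t'|k)\leq c\quad\text{for all $k<N$ such that $s|k=t|k$.}
$$
Then there is a walk of length exactly $2c$ in $Q_n$ from $\ell(s,t)$ to
$\ell(s,t')$.
\end{lemma}

\begin{proof}
We use induction on $\Ht(s)$. Let $N>n$ be such that, for every input $k$ of
$(s,t)$ with $s|k\neq t|k$, the integer $N$ exceeds $n(s|k,t|k)$ and has the
stated property for $(s|k,t|k)$. Let $c$ and $t'$ be given. By
Fact~\ref{basic}(3), $n(s,t')=n$ and $d(s,t')=d(s,t)$. So $(s,t')$ has the same
inputs as $(s,t)$.

For each input $k$ we choose integers $v_k^0,\dots,v_k^{2c}$, starting at
$\ell(s|k,t|k)$ and ending at $\ell(s|k,t'|k)$, such that consecutive terms
differ by at most $1$.

Suppose first that $s|k\neq t|k$. By Fact~\ref{basic}(1) we have
$n(s|k,t|k)\geq n\geq c$ and $t'|k\equiv_N t|k$. The displayed hypothesis is
inherited by $s|k$, $t|k$ and $t'|k$, so the inductive assumption gives the
required sequence. Note that in this case $d(s|k,t'|k)=d(s|k,t|k)$.

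If $s|k=t|k$, we let $v^r_k=\min\{r,\ell(s|k,t'|k)\}$. These numbers are at
most $c\leq n$, so by Fact~\ref{psi}(2) the direction at such an input is
irrelevant.

For $r\leq 2c$, carry out the computation of Definition~\ref{ell} for $(s,t)$
with two changes: use $v^r_k$ as the value of the input $k$, and add $r$ modulo
$2$ to $d(s,t)$ and to each $d(s|k,t|k)$. Call the result $y^r$. Then
$y^0=\ell(s,t)$ and $y^{2c}=\ell(s,t')$, and $y^r\sim_n y^{r+1}$ by
Fact~\ref{psi}(4).
\end{proof}

\section{Induced colorings and tame subtrees}

We aim to show that in every block family there is a pair on which $\ell$
vanishes in all coordinates. The first step is to reduce the behavior of $\ell$
on tuples to its behavior on single nodes. The argument is in the style of the regular
level sequences in \cite{VV}.

\begin{lemma}\label{transfer}
Let $\A\subseteq T^m$ be a block family, $R\subseteq R_\A$ a subtree,
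$E\subseteq\omega_1$ a stationary set and $L<\omega$. There are an uncountable
$E'\subseteq E$, nodes $t_\delta\in R$ of height $\delta$ for $\delta\in E'$,
and integers $n_i\geq L$ and $k_i<n_i$ for $i<m$, with the following property.
For all $\delta'<\delta$ in $E'$ there are $a<b$ in $\A$ such that, for each
$i<m$:
\begin{enumerate}
\item $n(b_i,a_i)=n_i$ and $b_i(\delta)=a_i(\delta')=k_i$;
\item all inputs of $(b_i,a_i)$ or $(a_i,b_i)$ before $k_i$ have value $0$;
\item $\ell$ and $d$ take the same values on $(b_i|k_i,a_i|k_i)$ as on
$(t_\delta,t_{\delta'})$, and likewise for the reversed pairs.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a limit ordinal $\delta\in E$ and a node $z\in R$ of height $\delta+1$.
Uncountably many $a\in\A$ have $z\subseteq a_0$ and all coordinates of height
greater than $\delta$. Uncountably many of these have the same restrictions
$a_i\restriction(\delta+1)$, for $i<m$. Let $k_i$ be the common value of
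$a_i(\delta)$. Since each $\equiv_n$ has finitely many classes, we can choose
among them distinct $a^\delta$ and $b^\delta$ such that
$n_i=n(b^\delta_i,a^\delta_i)$ exceeds $L$ and $k_i$, for all $i$. Let
$t_\delta=z\restriction\delta$.

By coherence there is $\xi<\delta$ such that all the $b_i^\delta$ agree on
$[\xi,\delta)$. Since they are one-to-one, we may also assume that $b^\delta_i$
takes no value below $n_i$ on this interval. Thus we can write
$b^\delta_i\restriction\delta=\sigma_i\conc u_\delta$, where
$\Ht(\sigma_i)=\xi$ and $u_\delta$ does not depend on $i$.

By the Pressing Down Lemma there is a stationary $E'\subseteq E$ on which
$\xi$, $\sigma_i$, $k_i$, $n_i$ and the $\equiv_{n_i+1}$-class of $a_i^\delta$
are constant, for all $i$. Intersecting $E'$ with a club, we may assume that
the coordinates of $a^{\delta'}$ have height less than $\delta$ whenever
$\delta'<\delta$ are in $E'$.

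Given such $\delta'$ and $\delta$, let $a=a^{\delta'}$ and $b=b^\delta$. Then
(1) follows from Fact~\ref{basic}(3). An input before $k_i$ lies in the range
of $\sigma_i$, which is an initial segment of both $a_i$ and $b_i$. This gives
(2). Finally, $b_i|k_i=\sigma_i\conc u_\delta$ and
$a_i|k_i=\sigma_i\conc u_{\delta'}$, and for $i=0$ these nodes are $t_\delta$
and $t_{\delta'}$. So (3) follows from Fact~\ref{prefix}.
\end{proof}

\begin{definition}
Let $c<\omega$. A subtree $R$ is {\em $c$-tame} if every chain family in $R$
has members $a<b$ such that $\ell(b,a)\leq c$.
\end{definition}

We show next that the availability of small values forces the existence of
large ones, of controlled size and in either direction.

\begin{lemma}\label{growth}
Suppose $R$ is a $c$-tame subtree. For every $r<\omega$ there is $C<\omega$
such that, for every chain family $\A$ in $R$ and every $e<2$, there are $a<b$
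in $\A$ with
$$
\ell(b,a)\leq C,\qquad \ell(b_0,a_0)\geq r,\qquad d(b_0,a_0)=e.
$$
\end{lemma}

\begin{proof}
Let $P(r,C)$ be the statement that every chain family in $R$ has members $a<b$
with $\ell(b,a)\leq C$ and $\ell(b_0,a_0)\geq r$. Thus $P(0,c)$ holds.

\begin{claim}\label{step}
Assume $P(r,C)$ and let $C'=c+1+2C$. Every chain family $\A$ in $R$ contains
two pairs $a<b$, each satisfying $\ell(b,a)\leq C'$ and $\ell(b_0,a_0)\geq r$,
which differ both in the parity of $\ell(b_0,a_0)$ and in the direction
$d(b_0,a_0)$.
\end{claim}

Of two integers which are at least $r$ and have different parities, one is at
least $r+1$. So the claim shows that $P(r,C)$ implies $P(r+1,C')$. By
induction, for every $r$ some $P(r,C)$ holds, and one more application of the
claim gives the lemma.

We now prove the claim. Say $\A\subseteq T^m$, and fix a countable limit
ordinal $\delta$. Pass to an uncountable subfamily of $\A$ in which the first
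coordinates have height greater than $\delta$ and agree on $\delta+1$. Let
$k^*$ be their common value at $\delta$. Shrink further so that any two members
are coordinatewise $\equiv_L$-equivalent, for some $L>\max\{k^*,C'\}$. By
tameness there are $a^\delta<b^\delta$ in this subfamily with
$\ell(b^\delta,a^\delta)\leq c$. By Fact~\ref{adjacent},
$\ell(a^\delta,b^\delta)\leq c+1$.

Choose $N$ greater than all the $n(b^\delta_i,a^\delta_i)$ and large enough for
Lemma~\ref{stable} to apply to all the pairs $(b_i^\delta,a_i^\delta)$ and
$(a_i^\delta,b_i^\delta)$. Let
$$
I=\{k<N: a^\delta_{m-1}|k=b^\delta_{m-1}|k\},
$$
and for $k\in I$ let $w^\delta_k=a^\delta_{m-1}|k$. Let $I_0$ be the set of
$k\in I$ with $\Ht(w^\delta_k)<\delta$, and let $I_1=I\setminus I_0$. Note that
$k^*\in I_1$ and that $w^\delta_{k^*}$ has height $\delta$.

By the Pressing Down Lemma there is a stationary set $E$ on which $k^*$, $N$,
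$I_0$, $I_1$, the nodes $w^\delta_k$ for $k\in I_0$, and the
$\equiv_N$-classes of all the $a_i^\delta$ and $b_i^\delta$ are constant. We
may assume that the coordinates of $b^{\delta'}$ have height less than $\delta$
whenever $\delta'<\delta$ are in $E$. The tuples $(w^\delta_k:k\in I_1)$, for
$\delta\in E$, listed in increasing order, form a chain family in $R$ whose
first coordinates are the $w^\delta_{k^*}$. The order in which the indices are
listed does not depend on $\delta$, since it is determined by the
$\equiv_N$-class of $a^\delta_{m-1}$. By $P(r,C)$ there are $\delta'<\delta$ in
$E$ such that
\begin{equation}\label{cut}
\ell(w^\delta_{k^*},w^{\delta'}_{k^*})\geq r
\quad\text{and}\quad
\ell(w^\delta_k,w^{\delta'}_k)\leq C\ \text{ for all }k\in I.
\end{equation}
Here we use that $w^\delta_k=w^{\delta'}_k$ for $k\in I_0$. We check that the
two pairs
$$
a^{\delta'}<b^\delta\qquad\text{and}\qquad b^{\delta'}<a^\delta
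$$
are as required.

Fix $i<m$, and let $(s,t,t')$ be either $(b_i^\delta,a_i^\delta,a_i^{\delta'})$
or $(a_i^\delta,b_i^\delta,b_i^{\delta'})$. Then $t'\equiv_N t$ and
$n=n(s,t)>C'$. If $k<N$ and $s|k=t|k$, then $k\in I$, $s|k=w^\delta_k$ and
$t'|k=w^{\delta'}_k$. So, by (\ref{cut}) and Lemma~\ref{stable}, there is a
walk of length $2C$ in $Q_n$ from $\ell(s,t)$ to $\ell(s,t')$. It starts at a
vertex $\leq c+1$, so all its vertices are $\leq C'<n$ and it does not use the
loop. Therefore $\ell(s,t')\leq C'$, and $\ell(s,t')$ has the same parity as
$\ell(s,t)$. Also $d(s,t')=d(s,t)$.

The numbers $\ell(b_0^\delta,a_0^\delta)$ and $\ell(a_0^\delta,b_0^\delta)$ are
adjacent and lie below the loop, so they have different parities. The
corresponding directions are different as well. By the previous paragraph the
same is true of our two pairs.

Finally, let $i=0$. Then $k^*$ is an input of $(s,t')$, and by (\ref{cut}) its
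value lies between $r$ and $C$. All earlier inputs belong to $I_0$ and so have
value $0$. By Fact~\ref{priority}(1), $\ell(s,t')\geq r$.
\end{proof}

In order to find tame subtrees we introduce the induced colorings. Let $M$ be a
model and $z\in T$. A sequence $(z_q:q<\omega)$ in $T\cap M$ {\em approximates}
$z$ if every $W\in M$ with $z\in W$ contains all but finitely many $z_q$. Such
a sequence exists, since $M$ is countable and, by elementarity, any finitely
many such sets $W$ have a common element in $T\cap M$. Each $k\in\ran(z)$ lies
in $\ran(z_q)$ for all large $q$. Passing to a subsequence, we can arrange that
$$
p(k)=\lim_{q\to\infty}\ell(z|k,z_q|k)
$$
exists in $\omega\cup\{\infty\}$, for every $k\in\ran(z)$.

\begin{definition}
A function $p:\ran(z)\to\omega\cup\{\infty\}$ obtained in this way is called a
coloring {\em induced} on $z$ by $M$.
\end{definition}

\begin{lemma}\label{tame}
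Suppose $B\subseteq T$ is uncountable and $\ell(s,t)\leq j$ for all $s,t\in B$.
Then $R_B$ contains a $(j+1)$-tame subtree.
\end{lemma}

\begin{proof}
We may assume that $R_B$ itself is not $(j+1)$-tame. Fix a chain family
$\A\subseteq T^m$ in $R_B$ with no members $a<b$ such that $\ell(b,a)\leq j+1$.
Let $R=R_\A$, and note that $R\subseteq R_B$.

\begin{claim}\label{induced}
If $M$ is a model containing $B$ and $\A$, and $p$ is induced by $M$ on a node
$z\in R$, then $p(k)\leq j$ for all $k\in\ran(z)$.
\end{claim}

\begin{proof}
Let $(z_q:q<\omega)$ be the sequence which gives $p$. Suppose the claim fails,
and let $k$ be $<_z$-least with $p(k)>j$.

Assume first that $p(k)$ is finite. Since $z\in R_B$, there are distinct
$s,t\in B$ extending $z$ such that $n=n(s,t)$ exceeds $k$ and $p(k)$. The set
$$
W=\{z'\in T: z'\equiv_n z\text{ and some }t'\in B\text{ extends }z'
\text{ and satisfies }t'\equiv_{n+1}t\}
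$$
contains $z$. It belongs to $M$, because it is defined from $T$, $B$ and
finitely many finite objects. Choose $q$ so large that $z_q\in W$ and
$\ell(z|k',z_q|k')=p(k')$ for all $k'<n$ with $k'\leq_z k$. Let $t'$ witness
that $z_q\in W$. Then $n(s,t')=n$. The input $k$ of $(s,t')$ has value
$p(k)<n$, and all earlier inputs have value at most $j$. By
Fact~\ref{priority}(1), $\ell(s,t')\geq p(k)>j$. This contradicts the
assumption on $B$.

Assume now that $p(k)=\infty$. Since $z\in R_\A$, there are distinct
$a,b\in\A\setminus M$ such that $a_0$ and $b_0$ extend $z$ and each
$n_i=n(b_i,a_i)$ exceeds $k$ and $j$. Let $n=\max_i n_i$. Let $W$ be the set of
$z'\in T$ such that $z'\equiv_n z$ and, for some $a'\in\A$, we have
$z'\subseteq a'_0$ and $a'_i\equiv_{n_i+1}a_i$ for all $i<m$. Again
$z\in W\in M$. Choose $q$ so large that $z_q\in W$, $\ell(z|k,z_q|k)\geq 2n$,
and $\ell(z|k',z_q|k')\leq j$ for all $k'<n$ with $k'<_z k$. By elementarity
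there is a witness $a'\in M$ to $z_q\in W$, and then $a'<b$.

For each $i$ we have $n(b_i,a'_i)=n_i$. Since $\A$ is a chain family, $b_i$
extends $z$ and $a_i'$ extends $z_q$. So the input $k$ of $(b_i,a_i')$ has
value at least $2n_i$, and all earlier inputs have value at most $j$. By
Fact~\ref{priority}(2), $\ell(b,a')\leq j+1$. This contradicts the choice of
$\A$.
\end{proof}

We conclude that $R$ is $j$-tame, and hence $(j+1)$-tame. Let $\mathcal C$ be a
chain family in $R$, and let $M$ be a model containing $B$, $\A$ and
$\mathcal C$. Pick $b\in\mathcal C\setminus M$ and a node $z\in R$ which
properly extends the last coordinate of $b$. Then there are integers $k_i$ such
that $b_i=z|k_i$ for all $i$. Let $(z_q:q<\omega)$ give an induced coloring on
$z$. The set of $z'\in T$ for which the tuple $(z'|k_i)_i$ is defined and lies
in $\mathcal C$ belongs to $M$ and contains $z$. So, for large $q$, the tuple
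$a=(z_q|k_i)_i$ is in $\mathcal C\cap M$ and, by Claim~\ref{induced},
$\ell(b,a)\leq j$. As $a<b$, we are done.
\end{proof}

\begin{lemma}\label{unbounded}
The function $\ell$ is unbounded on $B\times B$, for every uncountable
$B\subseteq T$.
\end{lemma}

\begin{proof}
Suppose that $\ell\leq j$ on $B\times B$. We may assume that $B$ has at most
one node on each level. By Lemma~\ref{tame} there is a $(j+1)$-tame subtree
$R\subseteq R_B$. Let $C$ be given by Lemma~\ref{growth} for $r=j+1$. Apply
Lemma~\ref{transfer} to $B$ and $R$, with $E=\omega_1$ and $L=C$. The resulting
nodes $t_\delta$ form a chain family in $R$, so there are $\delta'<\delta$ with
$$
j+1\leq\ell(t_\delta,t_{\delta'})\leq C\leq n_0.
$$
If $a,b\in B$ correspond to $\delta'$ and $\delta$, then
Fact~\ref{priority}(1) gives $\ell(b,a)\geq j+1$, a contradiction.
\end{proof}

If $s\neq t$ and some input of $(s,t)$ has nonzero value, let
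$\lambda(s,t)=\Ht(s|k)$, where $k$ is the first such input. In all other cases
let $\lambda(s,t)=\omega_1$. We can now prove the partition property of $\ell$.

\begin{theorem}\label{partition}
Let $\A\subseteq T^m$ be a block family, $E\subseteq\omega_1$ a stationary set
and $e<2$. There are $a<b$ in $\A$ such that, for all $i<m$,
$$
\ell(b_i,a_i)=e,\qquad \ell(a_i,b_i)=1-e,\qquad
\lambda(b_i,a_i),\ \lambda(a_i,b_i)\in E.
$$
\end{theorem}

\begin{proof}
Apply Lemma~\ref{transfer} with $R=R_\A$ and $L=1$, and let $n=\max_i n_i$.
Suppose that $\delta'<\delta$ are in $E'$ and that
$\ell(t_\delta,t_{\delta'})>2n$. Then $\ell(t_{\delta'},t_\delta)\geq 2n$, by
Fact~\ref{adjacent}. For the corresponding pair $a<b$ and every $i<m$,
Fact~\ref{priority}(3) gives
$$
\ell(b_i,a_i)=d(t_\delta,t_{\delta'})\quad\text{and}\quad
\ell(a_i,b_i)=1-d(t_\delta,t_{\delta'}).
$$
Moreover, $\lambda(b_i,a_i)=\delta$ and $\lambda(a_i,b_i)=\delta'$.

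Such $\delta'<\delta$ exist by Lemma~\ref{unbounded} and Fact~\ref{adjacent}.
So $\A$ has members $a<b$ with $\ell(b,a)\leq1$. As $\A$ was arbitrary, this
shows that $T$ is $1$-tame. We may therefore apply Lemma~\ref{growth} to $T$
and the chain family $\{t_\delta:\delta\in E'\}$. It gives $\delta'<\delta$
with $\ell(t_\delta,t_{\delta'})>2n$ and $d(t_\delta,t_{\delta'})=e$. The
corresponding pair is as required.
\end{proof}

\section{The main theorem}

We now associate to each $S\subseteq\omega_1$ a topology on $T$. For $s\in T$
let
$$
V^S(s)=\{t\in T:\ell(s,t)=0\text{ and }\lambda(s,t)\notin S\},
$$
and note that $s\in V^S(s)$. The parameter $S$ is needed only to obtain many
different spaces. For a single counterexample one can take $S=\emptyset$.

\begin{definition}
For $x\in T$ and $n<\omega$, let $U^S_n(x)$ be the set of all $y\in V^S(x)$
such that $y\equiv_n x$ and $y|k\in V^S(x|k)$ for every $k\in\ran(x)\cap n$.
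\end{definition}

The sets $U^S_n(x)$ decrease with $n$ and their intersection is $\{x\}$. By
Fact~\ref{basic}(1), if $y\in U^S_n(x)$ and $k\in\ran(x)\cap n$ then
$y|k\in U^S_n(x|k)$.

\begin{lemma}\label{clopen}
For all $x,y\in T$ and $n<\omega$ there is $N$ such that $U^S_N(y)$ is either
contained in or disjoint from $U^S_n(x)$.
\end{lemma}

\begin{proof}
We first show that, for $s,t\in T$ and all large $N$, the set $U^S_N(t)$ is
contained in or disjoint from $V^S(s)$. This is clear if $s=t$. Otherwise, let
$N>n(s,t)$ be large enough for Lemma~\ref{stable} to apply to $(s,t)$ and to
each $(s|k,t|k)$, where $k$ is an input of $(s,t)$ with $s|k\neq t|k$. Let
$t'\in U_N^S(t)$. If $k<N$ and $s|k=t|k$, then
$\ell(s|k,t'|k)=\ell(t|k,t'|k)=0$. So the lemma applies to all these pairs with
$c=0$. It follows that $\ell(s,t')=\ell(s,t)$, and that every input has the
same value for $(s,t')$ as for $(s,t)$. Hence also
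$\lambda(s,t')=\lambda(s,t)$, and so $t'\in V^S(s)$ iff $t\in V^S(s)$.

Now let $x$, $y$ and $n$ be given. If $y\not\equiv_n x$ then $U^S_n(y)$ is
disjoint from $U^S_n(x)$. Otherwise take $N\geq n$ which works, in the sense of
the previous paragraph, for $(x,y)$ and for all $(x|k,y|k)$ with
$k\in\ran(x)\cap n$. If $y'\in U^S_N(y)$ then $y'\equiv_n x$, and
$y'|k\in U^S_N(y|k)$ for each such $k$. Therefore $y'\in U^S_n(x)$ iff
$y\in U^S_n(x)$.
\end{proof}

By Lemma~\ref{clopen} there is a topology on $T$ in which
$\{U^S_n(x):n<\omega\}$ is a base of clopen neighborhoods of $x$, for every
$x$. We denote the resulting space by $X_S$. It is first countable,
zero-dimensional and Hausdorff, and so it is regular. It is also
submetrizable, since the classes of the relations $\equiv_n$ generate a coarser
separable metric topology.

\begin{lemma}\label{pairs}
Let $(x^\alpha:\alpha<\omega_1)$ be a sequence in $T^m$, let $n<\omega$, and
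let $E\subseteq\omega_1\setminus S$ be stationary.
\begin{enumerate}
\item There are $\alpha<\beta$ such that, for all $i<m$, we have
$x_i^\alpha\in U^S_n(x_i^\beta)$, and either $x^\alpha_i=x^\beta_i$ or
$\lambda(x^\beta_i,x^\alpha_i)\in E$.
\item There are $\alpha<\beta$ such that $x_i^\beta\in U^S_n(x_i^\alpha)$ for
all $i<m$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that the $\equiv_n$-class of $x^\alpha_i$ does not depend on
$\alpha$. Consider the finitely many functions $\alpha\mapsto x^\alpha_i$ and
$\alpha\mapsto x^\alpha_i|k$, for $i<m$ and $k\in\ran(x_i^\alpha)\cap n$.
Passing to an uncountable set of indices, we may assume that each of them is
constant or one-to-one. If all are constant there is nothing to prove.
Otherwise, as the levels of $T$ are countable, we may assume that the
one-to-one functions together enumerate a block family in increasing order.

Apply Theorem~\ref{partition} to this family and $E$, with $e=0$. We obtain
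$\alpha<\beta$ such that, for each of our functions $f$, either
$f(\alpha)=f(\beta)$, or $\ell(f(\beta),f(\alpha))=0$ and
$\lambda(f(\beta),f(\alpha))\in E$. In both cases $f(\alpha)\in V^S(f(\beta))$.
This proves (1). Taking $e=1$ gives (2) in the same way.
\end{proof}

\begin{lemma}\label{hshl}
If $\omega_1\setminus S$ is stationary then $X_S^\omega$ is hereditarily
separable and hereditarily Lindel\"of.
\end{lemma}

\begin{proof}
If $X_S^\omega$ is not hereditarily separable, it has points $x^\beta$ with
neighborhoods $O_\beta$, for $\beta<\omega_1$, such that
$x^\alpha\notin O_\beta$ whenever $\alpha<\beta$. We may assume that there are
fixed $m$ and $n$ such that
$$
O_\beta=\{y: y_i\in U^S_n(x^\beta_i)\text{ for all }i<m\}.
$$
This contradicts Lemma~\ref{pairs}(1). If $X_S^\omega$ is not hereditarily
Lindel\"of, there is a sequence of the same form with $x^\beta\notin O_\alpha$
whenever $\alpha<\beta$. This contradicts Lemma~\ref{pairs}(2).
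\end{proof}

\begin{lemma}\label{nobasic}
No uncountable $Y\subseteq X_S$ has a countable network or embeds in the
Sorgenfrey line.
\end{lemma}

\begin{proof}
Suppose $Y$ has a countable network. Choose for each $x\in Y$ a member of the
network which contains $x$ and is included in $U^S_0(x)$. The same set is
chosen for all $x$ in an uncountable $B\subseteq Y$. Then $\ell$ vanishes on
$B\times B$, contrary to Lemma~\ref{unbounded}.

Suppose $g$ embeds $Y$ in the Sorgenfrey line. For each $x\in Y$ there is a
rational $q>g(x)$ such that every $y\in Y$ with $g(x)\leq g(y)<q$ lies in
$U^S_0(x)$. The same $q$ works for all $x$ in an uncountable $B\subseteq Y$. If
$x,y\in B$ and $g(x)<g(y)$ then $\ell(x,y)=0$, and so $\ell(y,x)=1$ by
Fact~\ref{adjacent}. Again this contradicts Lemma~\ref{unbounded}.
\end{proof}

\begin{lemma}\label{far}
If $S'\setminus S$ is stationary, there is no continuous one-to-one map from an
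uncountable subspace of $X_S$ into $X_{S'}$.
\end{lemma}

\begin{proof}
Suppose $g:Y\to X_{S'}$ is such a map. There are $n$ and distinct points
$y^\alpha\in Y$, for $\alpha<\omega_1$, such that $g$ maps
$Y\cap U^S_n(y^\alpha)$ into $U^{S'}_0(g(y^\alpha))$. Apply
Lemma~\ref{pairs}(1) to the pairs $(y^\alpha,g(y^\alpha))$, with
$E=S'\setminus S$. We obtain $\alpha<\beta$ such that
$y^\alpha\in U^S_n(y^\beta)$ and $\lambda(g(y^\beta),g(y^\alpha))\in S'$. Then
$g(y^\alpha)\notin U_0^{S'}(g(y^\beta))$, a contradiction.
\end{proof}

Partition $\omega_1$ into stationary sets $E_\xi$, for $\xi<\omega_1$, and
consider the sets $S=\bigcup_{\xi\in A}E_\xi$, where
$A\subseteq\omega_1\setminus\{0\}$. There are $2^{\aleph_1}$ of them and each
has stationary complement. For any two of them, at least one of the two
differences is stationary. A discrete or metrizable subspace of a hereditarily
separable space is second countable, and so has a countable network. Hence
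Lemmas~\ref{hshl}, \ref{nobasic} and \ref{far}, applied to the corresponding
spaces $X_S$, give our main result.

\begin{theorem}
There is, in $\ZFC$, a family of $2^{\aleph_1}$ first countable,
zero-dimensional, submetrizable spaces of cardinality $\aleph_1$ such that:
\begin{enumerate}
\item the countable power of each member is hereditarily separable and
hereditarily Lindel\"of;
\item no uncountable subspace of a member is discrete, is metrizable, has a
countable network, or embeds in the Sorgenfrey line;
\item no uncountable space embeds in two different members.
\end{enumerate}
In particular, the three element basis conjecture for first countable regular
spaces is false, and every basis for the uncountable first countable regular
spaces has at least $2^{\aleph_1}$ elements. \qed
\end{theorem}

\begin{remark}
The bound is optimal, since there are only $2^{\aleph_1}$ first countable
topologies on $\omega_1$. The theorem also shows that the result of
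\cite{Gr89} does not extend from cometrizable to submetrizable spaces. We make
no claim that the spaces $X_S$ embed in perfectly normal compacta. Thus the
basis problem for subspaces of such compacta, and the related problem of
Fremlin discussed in \cite{GM}, are not decided here.
\end{remark}

\end{document}
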